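# Lagrangian universality and Turing completeness of finite-energy Euler flows in Euclidean space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Prescribe any smooth, volume-preserving, axisymmetric, swirl-free motion of a solid torus, for all time, and any positive tolerance, which may decay arbitrarily fast. We construct a global smooth finite-energy solution of the unforced Euler equations on $\mathbb R^3$ whose particles follow that motion within that tolerance, up to a change of clock. In particular, one such solution simulates a universal Turing machine step by step, on all tapes at once, in a bounded region.

## 1. Results

Moore [Mo] asked whether hydrodynamics can perform computations. The known positive answers each give up a basic feature of a free fluid.

- **Adapted metrics.** Cardona, Miranda, Peralta-Salas and Presas [CMPP] constructed a Turing complete steady Euler flow on $S^3$, for a metric designed for the machine. Adapted metrics also give time-dependent Euler examples in high dimension [CMP1] and steady Navier–Stokes examples [DGMP].
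- **Infinite energy.** Cardona, Miranda and Peralta-Salas [CMP2] constructed a Turing complete Beltrami field in Euclidean $\mathbb R^3$. It computes on an unbounded set and has infinite energy, a drawback they stress in [CMP3]. On the flat torus they obtain only tape-bounded machines.
- **External forces.** OpenAI [O] obtained universal computation for Navier–Stokes flows in flat domains by placing the machine in a body force.

Results that prescribe the motion of fluid particles likewise use a boundary control [GH] or a force [N], over a finite time. Here the metric is Euclidean, the energy is finite, and there is no force or boundary. Only the initial velocity is chosen.

In cylindrical coordinates put $\rho=r^2/2$ and $\mathbb H=\{x=(z,\rho):\rho>0\}$. An axisymmetric incompressible flow without swirl induces area-preserving flow maps $X_t$ of $\mathbb H$. A *motion* is the flow $(\varphi_s)_{s\ge0}$ of a smooth time-dependent Hamiltonian on $\mathbb H$ whose support is compact over bounded time intervals.

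Throughout, $K\subset\mathbb H$ denotes a closed round disc, that is, the section of a solid torus. Every compact subset of $\mathbb H$ lies in such a disc. For maps defined on $K$ set
$$\operatorname{dist}(P,Q)=\sum_{k\ge0}2^{-k}\min(1,\|P-Q\|_{C^k(K)}).$$

**Theorem 1.** *Let $\varphi$ be a motion, $K$ a disc, and $\eta:[0,\infty)\to(0,1)$ continuous. There are an axisymmetric swirl-free solution*
$$u\in\bigcap_k C([0,\infty);H^k(\mathbb R^3))\quad\text{of}\quad \partial_tu+u\cdot\nabla u=-\nabla p,\quad \operatorname{div}u=0,$$
*and an increasing homeomorphism $s\mapsto t(s)$ of $[0,\infty)$, such that*
$$\operatorname{dist}(X_{t(s)},\varphi_s)\le\eta(s)\qquad\text{for all }s\ge0 .$$

Call a Turing machine *reversible* if its one-step map $\Delta$ is injective. It halts where $\Delta$ is undefined. Universal reversible machines exist [B]. Section 7 recalls Moore's radix coding $c\mapsto x(c)\in\mathbb H$ of configurations, under which finite tapes give rational points.

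**Corollary 2.** *Let $M$ be a reversible Turing machine and let $\eta_n>0$ be any sequence. There are a solution $u$ as in Theorem 1, times $t_n\uparrow\infty$ and an integer $z_0$ with the following properties. All coding particles stay in one bounded region, and for every configuration $c$:*

1. *$|X_{t_n}(x(c))-x(\Delta^nc)|\le\eta_n$ whenever $\Delta^nc$ is defined;*
2. *the particle starting at $x(c)$ enters $\{z>z_0\}$ if and only if $M$ halts on $c$.*

*In particular, there is a Turing complete, smooth, finite-energy, unforced Euler flow on Euclidean $\mathbb R^3$.*

**Corollary 3.** *For each $K$ there is one such solution whose maps $X_t|_K$ are $C^\infty$-dense among all embeddings $K\to\mathbb H$ that preserve $dz\wedge d\rho$.*

**Scope.** The solutions are not steady, and the question in [CMP2] about Beltrami fields on the flat torus remains open. We give no bound on $t(s)$, and we do not claim that the initial velocity is computable or that the conclusions survive its perturbation.

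**Method.** Vortex rings stir the fluid and then leave for infinity, each group on a much slower time scale than the previous one. There are two difficulties.

First, a ring must leave no vorticity behind, since any debris would overwhelm the later, weaker rings. We construct $C^\infty$ solutions asymptotic to any finite collection of our rings with distinct speeds, with estimates uniform in the ratio of time scales (Sections 4–5). Second, the passage of a single ring produces only a shear. A two-ring manoeuvre supplies the missing directions (Section 6).

We use Arnold's energy–Casimir idea [A] and the Lie bracket method of control theory (compare [AS]). Solving backward from infinite time is standard for multi-solitons [Ma]. Dávila, del Pino, Musso and Parmeshwar [DDMP] used it for two symmetric planar vortex pairs, obtaining continuous vorticity.

## 2. Preliminaries

Write $e=(1,0)$, $\nabla^\perp h=(\partial_\rho h,-\partial_zh)$ and $\{h,\xi\}=\nabla^\perp h\cdot\nabla\xi$. We say $\xi$ is *transported by* $h$ if $\partial_t\xi+\{h,\xi\}=0$. Integrals are with respect to $dz\,d\rho$.

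The swirl-free axisymmetric Euler equations say that $\xi=\omega^\theta/r$ is transported by $\psi=G\xi$, where $-\psi_{\rho\rho}-\psi_{zz}/(2\rho)=\xi$. The kernel is
$$G(x,x')=\rho\rho'\operatorname*{avg}_{\omega\in S^3}\big((z-z')^2+|r\omega_0-r'\omega|^2\big)^{-3/2},\qquad \omega_0\in S^3.\tag{1}$$
It is symmetric and invariant under $z$-translations. Off the diagonal it is smooth up to $\rho=0$ and $\rho'=0$. For bounded $\rho,\rho'$ it is a symbol of order $-3$ in $z-z'$. Also $\int G\,dz=\min(\rho,\rho')$.

The equation is invariant under $z$-translations, scalings of space and time, and the reflection $\xi(z,\rho)\mapsto-\xi(-z,\rho)$. We use two classical facts; see [MB, Chapter 4] and [AHK].

**(F1)** Data in $C_c^\infty(\mathbb H)$ give unique solutions in $C_c^\infty(\mathbb H)$ for all $t\in\mathbb R$. They depend continuously on the data, and their velocities lie in every $H^k(\mathbb R^3)$. Convergence in $C_c^\infty(\mathbb H)$ includes having supports in a fixed compact set.

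Moreover, $|\partial_zG\xi|\le C\rho\|\xi\|_{L^1\cap L^\infty}$, and $\partial_\rho G\xi$ is bounded in terms of this norm and of $\max_{\operatorname{supp}\xi}\rho$. These bounds control supports over bounded times.

**(F2)** On compact subsets of $\mathbb H$, $G$ has the mapping properties of the planar inverse Laplacian. So the usual planar theory gives local existence for the modified equations below, and continuation while supports stay in a compact set.

More precisely, let $\zeta$ be transported by $\epsilon G\zeta+b$ on an interval of length $O(1/\epsilon)$. Suppose its support stays in a fixed compact set, near which $\int\|b\|_{C^k}dt\le C_k$ for all $k$. Then $C^k$ bounds propagate, uniformly in $\epsilon$. If $(\zeta',b')$ is another such pair and $\zeta'$ is bounded in $C^1$, Gronwall's inequality gives
$$\|\zeta-\zeta'\|_2(t)\le C\Big(\|\zeta-\zeta'\|_2(t_0)+\Big|\int_{t_0}^t\|b-b'\|_{C^1}\Big|\Big).$$

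## 3. Rings

A *ring* is a function $\bar\xi\in C_c^\infty(\mathbb H)$ with $\Gamma=\int\bar\xi>0$ and $\int z\bar\xi=0$, together with a speed $W>0$, a constant $\mu$ and a closed topological disc $D\subset\mathbb H$, satisfying the following conditions. Put $\bar\Psi=G\bar\xi-W\rho-\mu$.

- **(R1)** $\bar\Psi$ equals a constant $-5\kappa<0$ on $\partial D$, and its only critical point in $D$ is a nondegenerate maximum.
- **(R2)** $\bar\xi=f(\bar\Psi)1_D$, where $f$ is smooth, $f=0$ on $(-\infty,0]$, and $f'$ is positive and bounded on $(0,\infty)$.
- **(R3)** Put $w=f'(\bar\Psi)1_D$. Let $Y\subset L^2(w\,dx)$ be the orthogonal complement of the functions of $\bar\Psi$, and let $Y_0=\{q\in Y:\int zwq=\int\rho wq=0\}$. Then $\int wq\,G(wq)<\int wq^2$ for all nonzero $q\in Y_0$.

By compactness of $G$, the difference of the two sides in (R3) is coercive on $Y_0$. The function $\bar\xi(x-Wte)$ solves the Euler equations. Images of rings under scalings and reflection are also called rings, and all statements about one ring transfer to them.

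Set $D_s=\{x\in D:\bar\Psi\ge-s\kappa\}$. By the area-preserving Morse lemma and action–angle coordinates, $D$ has smooth area-preserving coordinates in which the level curves of $\bar\Psi$ are concentric circles, traversed with nonzero angular velocity. We call functions of $\bar\Psi$ *radial*. The projection $\Pi$ that subtracts the mean over each circle preserves every $H^k$. The operator $\Lambda=\{\bar\Psi,\cdot\}$ is invertible on smooth functions with zero circular means.

Thin rings go back to Fraenkel [F]. We prove the precise version needed here.

**Lemma 4.** *There are rings whose discs $D$ shrink to $x_0=(0,\frac12)$, with $\Gamma\to\Gamma_0>0$ and $W\to\infty$.*

*Proof.* Let $G_0$ have kernel $-\frac1{2\pi}\log|y-y'|$ on $\mathbb R^2$. Let $\xi_0=e^{-1/(1-|y|^2)}1_{|y|<1}$, $\Gamma_0=\int\xi_0$ and $\Psi_0=G_0\xi_0$. Then $\xi_0=f_0(\Psi_0)$ with $f_0$ as in (R2). Put $w_0=f_0'(\Psi_0)$.

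On angular mode $m\ge1$, $G_0$ has the positive kernel $\frac1{2m}(r_</r_>)^m$. For $m=1$, the operator $G_0w_0$ on $L^2(w_0)$ has the positive eigenfunction $-\Psi_0'$ with eigenvalue $1$. By Perron–Frobenius this is its simple top eigenvalue. Comparing kernels, its norm on mode $m$ is at most $1/m$. Thus $1-G_0w_0\ge0$ on the nonradial modes, with kernel spanned by $\partial_1\Psi_0$ and $\partial_2\Psi_0$. Since $\int y_i\partial_j\xi_0=-\delta_{ij}\Gamma_0$, the planar analogue of (R3) holds.

Write $x=x_0+\alpha y$ with $y\in B=\{|y|\le3\}$. By the standard expansion of $G$ (see [FS]), its kernel in these coordinates is that of $G_0$, plus a constant, plus $O(\alpha(|\log\alpha|+|\log|y-y'||))$. Removing the constant gives operators $G_\alpha$ that converge to $G_0$ in norm from $L^2(B)$ to $C(B)$.

For a constant $c$ chosen below, we solve
$$\Psi=G_\alpha f_0(\Psi)+c\Big(\int f_0(\Psi)-\Gamma_0\Big)-vy_2,\qquad\int y_2f_0(\Psi)=0,$$
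for $v\in\mathbb R$ and $\Psi\in C(B)$ even in $y_1$. At $\alpha=0$ a solution is $(\Psi_0,0)$, and the linearization there is Fredholm of index zero.

Let $(\phi,v)$ be in its kernel. Pairing with $\partial_2\xi_0$ gives $v=0$. The nonradial part of $\phi$ is then a multiple of $\partial_2\Psi_0$, and it vanishes by the moment condition.

The radial part is a multiple of the nonzero regular solution $\phi_*$ of $-\Delta\phi_*=w_0\phi_*$. The function $\phi_*-G_0w_0\phi_*$ is a constant $\beta$. If both $\beta$ and $\int w_0\phi_*$ vanished, $\phi_*$ would vanish for $|y|>1$, hence everywhere. So we can choose $c$ with $\beta\ne c\int w_0\phi_*$, and then the kernel is trivial.

The implicit function theorem gives solutions $\Psi_\alpha\to\Psi_0$. The convergence is smooth in the interior by elliptic regularity. Then $\bar\xi=\alpha^{-2}f_0(\Psi_\alpha)$ satisfies (R1) and (R2), with $W=v/\alpha$.

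Suppose (R3) failed for unit vectors $q_\alpha$ with $\alpha\to0$. Constants in the kernel do not affect the inequality, because $\int wq=0$ on $Y$. A weak $L^2$ limit of $\sqrt{f_0'(\Psi_\alpha)}\,q_\alpha$ would then violate the planar inequality.

Finally, $\int\bar\xi\,\partial_\rho\bar\Psi=0$. With $\psi=G\bar\xi$, integration by parts gives
$$W\Gamma=\int\bar\xi\,\psi_\rho=\frac12\int\psi_\rho(z,0)^2dz+\int\frac{\psi_z^2}{4\rho^2}.$$
Away from $x_0$ we have $\psi_z\to\Gamma_0\partial_zG(\cdot,x_0)$, which is not square integrable near $x_0$. Fatou's lemma gives $W\to\infty$. ∎

## 4. One ring in an external field

Consider a smooth rearrangement of $\bar\xi$, transported by its own stream function plus an external one. In the frame of its axial centre of mass $Z(t)$, it satisfies $\int z\xi=0$ and
$$\partial_t\xi+\{\Psi,\xi\}=0,\qquad\Psi=G\xi+g-V\rho,\qquad V=\dot Z=\frac1\Gamma\int\xi\,\partial_\rho(G\xi+g).\tag{2}$$
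We call $\xi$ *confined* if its support lies in the interior of $D_1$.

**Lemma 5 (relative energy).** *Let $(\xi,g)$ and $(\xi',g')$ be confined solutions of (2). Suppose $\xi'=f(\Theta)$ on $D_1$, with $\Theta$ transported by $\Psi'$. Put*
$$\sigma=\xi-\xi',\qquad I=-\int\Theta\sigma,\qquad\lambda=\|\Theta-\bar\Psi\|_{C^1}+\|g'\|_{C^1}.$$
*There are $\delta_0,C>0$, depending only on the ring, with the following property. On any time interval where $\|\sigma\|_2+\lambda\le\delta_0$ and $\int\lambda\,dt\le1$,*
$$\|\sigma\|_2^2\le CI,\qquad I(t)^{1/2}\le C\Big(I(t_0)^{1/2}+\Big|\int_{t_0}^t\|g-g'\|_{C^1}\Big|\Big),$$
*and $|V-V'|\le C(\|\sigma\|_2+\|g-g'\|_{C^1})$.*

*Proof.* The last bound follows from the formula for $V$.

Let $F(s)=\int_0^sf$ and let $F^*$ be its Legendre transform. We have $\int F^*(\xi)=\int F^*(\xi')=\int(\xi'\Theta-F(\Theta))$. So Young's inequality gives, for bounded $h$,
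$$I\ge\int h\sigma-\int_{D_1}\big[F(\Theta+h)-F(\Theta)-f(\Theta)h\big].\tag{3}$$
Taking $h=\sigma/\sup f'$ yields $\|\sigma\|_2^2\le CI$.

Put $\phi=G\sigma$. We claim that for large $M$, if $\|\sigma\|_2+\lambda\le1/M$, then
$$E:=I-\tfrac12\int\sigma\phi+M\Big(\int\rho\sigma\Big)^2\ge I/M.$$
Otherwise take counterexamples with $M=n$ and put $\delta_n^2=2I_n$, so that $\delta_n\to0$. A weak $L^2$ limit $\sigma_*$ of $\sigma_n/\delta_n$ satisfies
$$\int\sigma_*G\sigma_*\ge1,\qquad\int z\sigma_*=\int\rho\sigma_*=0.$$
Applying (3) to $\delta_nh$ gives $\int h\sigma_*-\frac12\int wh^2\le\frac12$ for all bounded $h$. Hence $\sigma_*=wq$ with $\int wq^2\le1$.

For smooth $J$ we have
$$0=\int \big(J(\xi_n)-J(\xi_n')\big)=\int J'(\xi_n')\sigma_n+O(\delta_n^2).$$
Thus $\int J'(\bar\xi)wq=0$. Since $f$ is injective where $f'>0$, we get $q\in Y_0$. This contradicts (R3) and proves the claim. So $E$ is comparable to $I$.

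Now put $\gamma=g-g'-(V-V')\rho$, so that $\Psi-\Psi'=\phi+\gamma$. Since $\int f(\Theta)\{h,\Theta\}=0$ for every $h$,
$$\dot I=-\int\sigma\{\phi+\gamma,\Theta\},\qquad\frac d{dt}\,\frac12\int\sigma\phi=\int\sigma\{\Psi',\phi\}+\int\xi\{\gamma,\phi\}.$$
The difference of these two expressions is
$$-\int\sigma\{\phi,\Theta-\Psi'\}-\Big[\int\sigma\{\gamma,\Theta\}+\int\xi\{\gamma,\phi\}\Big].$$
With $\rho$ in place of $\gamma$, the square bracket equals $\int\sigma\,\partial_z(\Theta-G\xi')$, because $\partial_zG$ is antisymmetric. Both $\nabla(\Theta-\Psi')$ and $\partial_z(\Theta-G\xi')$ are $O(\lambda)$ in $L^\infty(D_1)$. Also
$$\frac d{dt}\int\rho\sigma=-\int\xi\,\partial_zg+\int\xi'\partial_zg'.$$
Therefore $|\dot E|\le C\lambda E+C\|g-g'\|_{C^1}E^{1/2}$, and Gronwall's inequality finishes the proof. ∎

In the next lemma, $I$ is taken with $\xi'=\bar\xi$, $\Theta=\bar\Psi$ and $g'=0$.

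**Lemma 6 (confinement).** *Let $\xi$ solve (2) with $\operatorname{supp}\xi(t_0)\subset D_{1/2}$. Put*
$$\ell(t)=I(t_0)^{1/2}+\Big|\int_{t_0}^t\|g\|_{C^1(D)}\Big|.$$
*There is $\delta_1>0$ such that, as long as $\ell(t)+|\int_{t_0}^t\ell|\le\delta_1$, the solution is confined and*
$$\|\xi-\bar\xi\|_2\le C\ell,\qquad|V-W|\le C(\ell+\|g\|_{C^1}).$$
*During this time, a trajectory meeting $D_s$, with $\frac12\le s\le4$, stays in $D_{s+1/4}$. We may take $t_0=\infty$ and $I(t_0)=0$ if $\xi(t)\to\bar\xi$ in $L^2$ with support eventually in $D_{1/2}$.*

*Proof.* We argue by continuity. While $\xi$ is confined, Lemma 5 gives the two estimates.

Inequality (3) with $h=\frac\kappa41_{D_1\setminus D_{1/4}}$ shows that the mass of $\xi$ outside $D_{1/4}$ is $O(\ell^2)$. This part of $\sigma$ induces a velocity $O(\ell)$, by the bound $\|\nabla G\zeta\|_\infty\le C\|\zeta\|_1^{1/2}\|\zeta\|_\infty^{1/2}$. The rest of $\sigma$ lies at positive distance from $D\setminus D_{1/2}$, so it also induces a velocity $O(\ell)$ there.

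Hence $|\frac d{dt}\bar\Psi|\le C(\ell+\|g\|_{C^1})$ along trajectories in $D\setminus D_{1/2}$. The total change is at most $C\delta_1\le\kappa/4$. In particular the support stays in $D_{3/4}$, which closes the argument. ∎

**Conventions.** We now consider *sequences* of solutions. For each member, the external fields vanish and the rings are exact for all sufficiently large $t$. Estimates are uniform along the sequence. They are asserted beyond thresholds, in $t$ and in the index, that may depend on the estimate.

External fields are measured in every $C^k$. We write $g\in S^{-m}$, and call $g$ a *symbol*, if $(t\partial_t)^jg=O(t^{-m})$ for all $j$. In a decomposition $g\in S^{-3}+O(t^{-N})$, both terms may be taken to vanish for large $t$, because dilated cutoffs are uniformly in $S^0$.

**Lemma 7 (approximate solutions).** *Let $g\in S^{-3}$ and let $N\ge3$ be an integer. For large $t$ there are area-preserving embeddings $\chi_t$ of a neighbourhood of $D_4$, radial functions $\beta$, and $R\in S^{-N}$, such that:*

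- *$\chi-\mathrm{id}$ and $\beta$ lie in $S^{-2}$;*
- *$\xi'=\bar\xi\circ\chi^{-1}$ solves (2) with external field $g+R$;*
- *the flow of $\Psi'$ is $\chi_t$ composed with the flow of $\bar\Psi+\beta$.*

*For each member of the sequence, $\chi-\mathrm{id}$, $\beta$ and $R$ vanish for large $t$.*

*Proof.* We first solve a stationary problem. Let $R$ be smooth with $\int R\,\partial_z\bar\xi=0$, and let $p\in\mathbb R$. We claim that there are a smooth $h$, a smooth radial $\beta$ and $v\in\mathbb R$, depending linearly and continuously on $(R,p)$, such that $q=\Lambda h$ satisfies
$$R+q-G(wq)+v\rho+\beta=0,\qquad\int zwq=0,\qquad\int\rho wq=p.\tag{4}$$

The functions $\Pi z$ and $\Pi\rho$ are independent in $L^2(w)$. By (R3) and the Lax–Milgram theorem, there are $q\in Y$ with the required moments and multipliers $v,m$ such that
$$q=\Pi\big(G(wq)-R-v\rho-mz\big).$$
This formula extends $q$ beyond the support of $w$, and elliptic bootstrapping shows that $q$ is smooth.

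Pair the formula with $w\,\partial_z\bar\Psi=\partial_z\bar\xi$. Since $\partial_z\bar\Psi=G(w\,\partial_z\bar\Psi)$ and $\partial_z\bar\Psi=-\Lambda\rho\in Y$, we get $m\Gamma=0$. Taking $h=\Lambda^{-1}q$ and letting $\beta$ cancel the radial part proves the claim.

Let $(h_*,\beta_*,v_*)$ be the solution for $R=0$ and $p=1$. Then
$$\int h_*\partial_z\bar\xi=-\int wh_*\Lambda\rho=\int w\rho\,\Lambda h_*=1.$$

We now iterate. Given $\chi$, $\beta$ and $V'$, let $k$ be the Hamiltonian that generates $\chi_t$. The function $\xi'=\bar\xi\circ\chi^{-1}$ is transported by $k+(\bar\Psi+\beta)\circ\chi^{-1}$. Define the residual
$$R=k+(\bar\Psi+\beta)\circ\chi^{-1}-(G\xi'+g-V'\rho-\mu).$$
Start from $\chi=\mathrm{id}$, $k=\beta=0$ and $V'=W$, for which $R=-g$.

Suppose $R\in S^{-n}$ with $n\ge3$, and $\int z\xi'=0$. Compose $\chi$ on the right with the time-one map of $h(t,\cdot)$, and add $\beta_1$ to $\beta$ and $v_1$ to $V'$, where $h,\beta_1,v_1\in S^{1-n}$. All nonlinear terms lie in $S^{-2}\cdot S^{1-n}\subset S^{-n-1}$. Modulo this class, $\xi'$ changes by $w\Lambda h$ and the new residual is
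$$R+\partial_th+\Lambda h-G(w\Lambda h)+v_1\rho+\beta_1.$$

Put $p(t)=\int_t^\infty\!\int R\,\partial_z\bar\xi$, which lies in $S^{1-n}$. Then $R+\dot ph_*$ is orthogonal to $\partial_z\bar\xi$. Let $(h_0,\beta_0,v_0)\in S^{-n}$ solve (4) for this function, with both moments zero. Choose
$$(h,\beta_1,v_1)=p\,(h_*,\beta_*,v_*)+(h_0,\beta_0,v_0).$$
The displayed residual becomes $\partial_th_0\in S^{-n-1}$. A $z$-translation of class $S^{-n-1}$ restores $\int z\xi'=0$.

Finitely many steps, each shrinking the domain slightly, prove the lemma. The formula for $V'$ in (2) follows from $\int z\xi'=0$. ∎

Now let $g=O(t^{-3})$, and let $\xi$ be the solution of (2) that equals $\bar\xi$ for large $t$. By Lemma 6 it is confined on a fixed half-line $t\ge L$. Let $\Theta$ be transported by $\Psi$ and equal $\bar\Psi$ for large $t$. It is defined on $D_3$, and $\xi=f(\Theta)$.

**Lemma 8 (smoothness).** *If $g\in S^{-3}+O(t^{-N})$ for every $N$, then $\Theta-\bar\Psi=O(t^{-2})$ in every $C^k(D_2)$. If also all time derivatives of $g$ are bounded, then $\Theta-\bar\Psi$ and $V-W$ lie in $S^{-2}$.*

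*Proof.* Fix $k\ge1$ and take $N$ large. Apply Lemma 7 to the symbol part of $g$, and put $\Theta'=\bar\Psi\circ\chi^{-1}$. Lemma 5 gives $\|\sigma\|_2+|V-V'|=O(t^{1-N})$ for $\sigma=\xi-\xi'$.

Let $P_t$ be $\chi_t$ composed with the flow of $\bar\Psi+\beta$. The latter flow rotates each circle, so $\|P_t^{\pm1}\|_{C^j}=O(t^j)$. Let $\Xi_t$ be the flow of the Hamiltonian $(\Psi-\Psi')\circ P$ from time $t$ to $\infty$. Then
$$\Theta=\bar\Psi\circ\Xi_t\circ P_t^{-1},\qquad\Theta'=\bar\Psi\circ P_t^{-1}.$$

Assume $\|\sigma\|_{C^k}\le1$ on $[t,\infty)$. Interpolating to $C^{k-1,1/2}$ and using Schauder estimates, we get
$$\|\nabla(\Psi-\Psi')\|_{C^k}=O(t^{-\vartheta(N-1)})$$
on this half-line, with $\vartheta>0$ depending only on $k$. Hence
$$\|\Xi_t-\mathrm{id}\|_{C^k(D_3)}=O(t^{k+2-\vartheta(N-1)}),\qquad\|\Theta-\Theta'\|_{C^k(D_2)}=O(t^{2k+2-\vartheta(N-1)}).$$
The last bound also holds for $\sigma=f(\Theta)-f(\Theta')$. For large $N$ and $t$ it improves the assumption, which therefore holds by backward continuity.

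Thus $\Theta-\bar\Psi\in S^{-2}+O(t^{-N'})$ in $C^k$, for all $k$ and $N'$. This proves the first assertion.

Under the extra hypothesis, the equation shows that all time derivatives of $\Theta$ are bounded. Interpolation in time shows that any given time derivative of the remainder is $O(t^{-N'/2})$. As $N'$ is arbitrary, $\Theta-\bar\Psi\in S^{-2}$. The same argument gives $g\in S^{-3}$, and hence $V-W\in S^{-2}$. ∎

By (F2), the $C^k$ bounds on $\xi$ extend to the whole half-line $t\ge L$.

## 5. Many rings

A *list* $\mathcal L$ is a finite collection of rings $\bar\xi_j$ with distinct nonzero speeds $W_j$, together with offsets $c_j\in\mathbb R$. Fix a smooth cutoff $\theta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Consider the system in which each $\xi_j$ solves (2) with
$$g_j=\theta(t/T)\sum_{i\ne j}(G\xi_i)\big(\cdot+(Z_j-Z_i)e\big)+b_j,\tag{5}$$
and with $\xi_j=\bar\xi_j$ and $Z_j=W_jt+c_j$ for large $t$. When $b=0$ and $t\le T$, this system is the Euler equation for $\sum_j\xi_j(\cdot-Z_je)$.

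**Lemma 9.** *Suppose $b=O(t^{-3})$. The following statements hold uniformly in $T$.*

*(a) The solution exists and is confined for $t\ge L$, with $\|\xi_j-\bar\xi_j\|_2=O(t^{-2})$ and $Z_j-W_jt-c_j=O(t^{-1})$. Here $L$ depends only on the list and on the $C^1$ bound for $b$.*

*(b) If $b\in S^{-3}+O(t^{-N})$ for every $N$, then $\Theta_j-\bar\Psi_j=O(t^{-2})$ in every $C^k$. If $b\in S^{-3}$, then $\Theta_j-\bar\Psi_j\in S^{-2}$ and $Z_j-W_jt-c_j\in S^{-1}$.*

*(c) Suppose $b'\in S^{-3}$ and $\|b-b'\|_{C^1}\le\delta t^{-N}$, where $N>2$ and $\delta$ may vary along the sequence. Then, for large $t$,*
$$\|\xi_j-\xi_j'\|_2+t^{-1}|Z_j-Z_j'|\le C\delta\,t^{1-N}.$$

*Proof.* (a) While the rings are confined and $|Z_j-W_jt-c_j|\le1$, their mutual distances are comparable to $t$. So $g_j=O(t^{-3})$. Lemma 6, with $\ell=O(t^{-2})$, improves these assumptions when $L$ is large.

(b) Suppose $g_j\in S^{-3}+O(t^{-N})$ for all $j$. This is true for $N=3$. Let $(\xi_j^\sharp,Z_j^\sharp)$ solve (2) with the symbol part of $g_j$ and the same final data. By Lemma 8, $\xi_j^\sharp$ and $Z_j^\sharp/t$ lie in $S^0$. By Lemma 5,
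$$\|\xi_j-\xi_j^\sharp\|_2+t^{-1}|Z_j-Z_j^\sharp|=O(t^{1-N}).$$
Insert this in (5). Since the kernel is a symbol of order $-3$, we obtain $g_j\in S^{-3}+O(t^{-N-2})$. By induction, Lemma 8 applies to $\xi_j$ itself. If $b\in S^{-3}$, differentiating the system shows that all time derivatives of $g_j$ are bounded, so the second part of Lemma 8 applies too.

(c) Let
$$m=\sup_{t\ge L}\,t^{N-1}\sum_j\big(\|\xi_j-\xi_j'\|_2+t^{-1}|Z_j-Z_j'|\big).$$
It is finite because the two solutions eventually agree. By (5), $\|g_j-g_j'\|_{C^1}\le C(\delta+mt^{-2})t^{-N}$. Part (b) allows us to apply Lemma 5, which gives $m\le C(\delta+mL^{-2})$. Now take $L$ large. ∎

**Proposition 10.** *For each list, the solutions with $b=0$ converge as $T\to\infty$ to a smooth Euler solution $\xi^{\mathcal L}$, which extends to all $t\in\mathbb R$. It is a sum $\sum_j\xi_j(\cdot-Z_je)$ with, as $t\to\infty$,*
$$\|\xi_j-\bar\xi_j\|_{C^k}=O(t^{-2})\ \text{ for all }k,\qquad Z_j=W_jt+c_j+O(t^{-1}).$$
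*Each $\xi_j$ is eventually supported in its disc $D_{1/2}$. A time translate of $\xi^{\mathcal L}$ is the solution for a list with shifted offsets.*

*Proof.* Let $T'>T$. The solution with cutoff $T'$ solves the system with cutoff $T$ and with a forcing $b=O(t^{-3})$ supported in $t\ge T$. Lemma 9(c), with $N=5/2$ and $\delta=CT^{-1/2}$, shows that the solutions form a Cauchy family. Lemma 9(b) gives smooth convergence and the estimates, and (F1) extends the limit to all times. The same comparison shows that translating the cutoff in time does not change the limit. ∎

Write $\psi^{\mathcal L}=G\xi^{\mathcal L}$. On compact sets it is $O(t^{-3})$ in every $C^k$ as $t\to\infty$. Let $\epsilon\mathcal L'$ denote the list $\mathcal L'$ with all vorticities and speeds multiplied by $\epsilon$.

The next result says that the list $\mathcal L\cup\epsilon\mathcal L'$ acts first as $\mathcal L$ and then as $\mathcal L'$, and that the addition is small in $C^\infty$.

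**Proposition 11 (composition).** *Write $\xi^{\mathcal L\cup\epsilon\mathcal L'}=\xi_\epsilon+\epsilon\zeta_\epsilon$, separating the vorticity of the two lists. As $\epsilon\to0$:*

1. *$\xi_\epsilon(t)\to\xi^{\mathcal L}(t)$ and $\zeta_\epsilon(t)$ stays bounded in $C_c^\infty(\mathbb H)$, locally uniformly in $t\in\mathbb R$.*
2. *$\zeta_\epsilon(\tau/\epsilon)\to\xi^{\mathcal L'}(\tau)$ in $C_c^\infty(\mathbb H)$ for each $\tau>0$.*
3. *The rings of the two lists are confined for $t\ge L$ and $\epsilon t\ge L'$ respectively, with $L,L'$ fixed. On these ranges their centres converge uniformly, in the respective time variables.*
4. *For every $K$ and $k$,*
$$\int_0^\infty\big\|\psi^{\mathcal L\cup\epsilon\mathcal L'}(t)-\psi^{\mathcal L}(t)-\epsilon\psi^{\mathcal L'}(\epsilon t)\big\|_{C^k(K)}\,dt\to0.\tag{6}$$

*Proof.* Use system (5) for the union, with no additional forcing, along an arbitrary sequence with $\epsilon\to0$ and $\epsilon T\to\infty$. Put $\tau=\epsilon t$, and call the rings of $\mathcal L$ *fast* and the others *slow*.

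The fast rings solve (5) for $\mathcal L$, forced by the field of the slow ones. After division by $\epsilon$, the slow rings solve (5) for $\mathcal L'$ in the time $\tau$, forced by $\epsilon^{-1}$ times the field of the fast ones. Note that $t\partial_t=\tau\partial_\tau$.

*Step 1: supports.* We claim that there are $L'$, a compact set $K_0$ and $L$ such that, for $t\ge L$:

- the fast rings are confined, with centres within $1$ of their free positions;
- the same holds for the slow rings when $\tau\ge L'$;
- the slow vorticity lies in $K_0$ when $\tau\le L'$.

Argue by backward continuity. While these statements hold, the two groups are at distance at least $ct$. The forcing on the fast rings is therefore $O(\epsilon t^{-3})$, and the forcing on the slow rings is $O(\epsilon^2\tau^{-3})$. Lemma 9(a) improves the first two statements, with $L'$ depending only on $\mathcal L'$.

For $\tau\le L'$, the total slow vorticity $\epsilon\zeta$ is transported by $\epsilon G\zeta+b$, where the fast field $b$ is $O(t^{-3})$ on compact sets. Use the bounds in (F1) to choose $K_0$ so that the support stays in its interior whenever $\int\|b\|_{C^1(K_0)}dt$ is small. Then choose $L$ large. This improves the third statement.

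*Step 2: the interaction is slowly varying to every order.* Consider three fields:

- the slow field in the frame of each fast ring;
- the fast field in the frame of each slow ring, for large $\tau$;
- the fast field $b$ on any fixed compact set.

Let $(H_N)$ be the statement that all three lie in $S^{-3}+O(t^{-3-N})$, in the original time units. Step 1 gives $(H_0)$. We show that $(H_N)$ implies $(H_{N+2})$.

Replace the forcing of each group by its symbol part, and mark the resulting solutions by $\sharp$. By Lemma 9(b), their profiles and their centres divided by $t$ lie in $S^0$.

For the fast group, Lemma 9(c) gives
$$\|\xi_j-\xi_j^\sharp\|_2+t^{-1}|Z_j-Z_j^\sharp|=O(t^{-N-2}).$$
For the slow group, the discarded forcing is $O(\epsilon^{N+2}\tau^{-N-3})$ in slow units. So for $\tau$ beyond some threshold $L_N'$, the slow profiles $\zeta_i$ satisfy
$$\|\zeta_i-\zeta_i^\sharp\|_2+\tau^{-1}|Z_i-Z_i^\sharp|=O(\epsilon^{N+2}\tau^{-N-2})=O(t^{-N-2}).$$

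It remains to describe $\zeta$ for $\tau\le2L_N'$. Start from $\sum_i\zeta_i^\sharp(\cdot-Z_i^\sharp e)$ at $\tau=2L_N'$. Let $\zeta^\sharp$ be transported backward by $\epsilon G\zeta^\sharp+b^\sharp$, where $b^\sharp$ is the symbol part of $b$. As in Step 1, its support stays in a fixed compact set for large $t$. By (F2), it is bounded in every $C^k$ and
$$\|\zeta-\zeta^\sharp\|_2=O(\epsilon^{N+2}+t^{-N-2})=O(t^{-N-2}).$$
Since $\tau$ is bounded here, repeated differentiation of
$$t\partial_t\zeta^\sharp=-\{\tau G\zeta^\sharp+tb^\sharp,\zeta^\sharp\}$$
shows that $\zeta^\sharp\in S^0$.

Insert these descriptions in the kernel (1), joining the two descriptions of the slow field by a partition of unity on $L_N'\le\tau\le2L_N'$. This gives $(H_{N+2})$.

*Step 3: convergence.* By Step 2 and Lemma 9(b), the fast profiles are bounded in every $C^k$ for $t\ge L$, and so are the slow profiles for $\tau\ge L'$. By Lemma 9(c) with $b'=0$, after enlarging $L$ and $L'$, the profiles and centres differ from those of the two uncoupled systems by $O(\epsilon)$. The sequence was arbitrary, so these estimates are uniform and persist at $T=\infty$.

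By (F2), $\zeta_\epsilon$ is bounded in every $C^k$ down to $t=L$, and statement 2 follows. Statement 1 holds at $t=L$ by interpolation, and at other times by (F1). Statement 3 has also been proved.

Finally, on $K$ we have
$$G\xi_\epsilon(t)=O((1+t)^{-3}),\qquad G\zeta_\epsilon(\tau/\epsilon)=O((1+\tau)^{-3})$$
in every $C^k$. Dominated convergence, in $t$ and in $\tau$ separately, gives (6). ∎

## 6. Generating all motions

Call a continuous path $P:[0,1]\to C^\infty(K,\mathbb H)$ with $P_0=\mathrm{id}$ *realizable on $K$* if it is a uniform limit of paths $s\mapsto X^{\mathcal L}_{t(s)}|_K$. Here $X^{\mathcal L}$ is the flow of $\xi^{\mathcal L}$ from time zero, and $t:[0,1)\to[0,\infty)$ is an increasing homeomorphism.

The trajectories of a good approximation stay in a compact set, where the velocity is $O(t^{-3})$. So the limit $X_\infty^{\mathcal L}|_K$ exists and is an area-preserving embedding.

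Uniform limits of realizable paths are realizable. So are concatenations, provided the second path is realizable on a disc containing the final image of the first in its interior. This follows from (6), by splitting time at $t=\epsilon^{-1/2}$.

Let $\mathcal C$ be the set of $h\in C^\infty(\mathbb H)$ with the following property. For all $K$, $k$ and $\delta>0$, there are $\nu\in(0,\delta)$ and a path $P$ realizable on $K$ such that
$$\sup_s\|P_s-\mathrm{id}\|_{C^k(K)}\le\delta,\qquad\|P_1-\mathrm{id}-\nu\nabla^\perp h\|_{C^k(K)}\le\delta\nu.\tag{7}$$
The set $\mathcal C$ is closed. Iterating (7) on a larger disc is Euler's method for the field $\nabla^\perp h$. It shows that the forward flow of any $h\in\mathcal C$ is realizable on each disc, for as long as that flow is defined there.

Composing short flows now shows that $\mathcal C$ is a convex cone. Taking commutators of flows of duration $\sqrt\nu$ shows that
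$$\mathfrak g=\mathcal C\cap(-\mathcal C)$$
is a closed Lie algebra under the Poisson bracket. It contains the constants.

**Proposition 12.** *For every $y\in\mathbb R$, the function $H_y=\rho\,((z-y)^2+2\rho)^{-3/2}$ lies in $\mathfrak g$.*

*Proof.* The idea is as follows. A tiny slow ring at position $s$ on the axis has stream function nearly proportional to $H_s$. Its complete passage has no first-order effect, because $\int H_s\,ds=1$. We make it skip a short piece of its path by letting a fast ring pass around it.

*Step 1: the fast ring.* Fix $K$ and $k$, and choose $\rho_A>0$ with $4\rho_A<\min_K\rho$. By Lemma 4 and scaling, there are rings $A$ concentrated near $(0,\rho_A)$, with $W$ arbitrarily large and $\Gamma$ close to a positive constant.

Consider the inner strip $0\le\rho\le\rho_A/2$, and an outer strip $2\rho_A\le\rho\le\rho_1$ containing a neighbourhood of $K$. Near these strips, all derivatives of $\psi_A=G\bar\xi_A$ are $O((1+|z|)^{-3})$, uniformly in $W$. In the time $s=Wt$, particles obey
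$$dx/ds=W^{-1}\nabla^\perp\psi_A(x-se).$$
So the flow stays within $O(W^{-1})$ of the identity during the whole passage from $t=-\infty$ to $t=+\infty$. The resulting map is
$$S=\mathrm{id}+W^{-1}\nabla^\perp\!\int\psi_A\,dz+O(W^{-2}).$$

The map $S$ preserves $\rho$, because $\psi_A(x-Wte)-W\rho$ is conserved along trajectories. It also commutes with $z$-translations. Since $\int G\,dz=\min(\rho,\rho')$, we obtain, in every $C^j$,
$$S(z,\rho)=(z+d(\rho),\rho),\qquad d=\begin{cases}\Gamma/W+O(W^{-2})&\text{on the inner strip},\\ O(W^{-2})&\text{on the outer strip}.\end{cases}\tag{8}$$
The passage of the reflected ring gives $S^{-1}$. That passage is realizable, by starting the ring far away.

*Step 2: the slow ring.* Fix a ring $B$ of speed $1$ and shrink it, keeping its speed:
$$\xi_a(z,\rho)=a^{-2}\bar\xi_B(z/a,\rho/a^2).$$
Then $\|\xi_a\|_1=O(a)$, and $m=\int\rho\,\xi_a$ is a positive multiple of $a^3$.

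For $\tau>0$ put $\zeta^*(\tau)=\xi_a(\cdot-(y+d(0)+\tau)e)$. For $\tau<0$ let $\zeta^*$ be the Euler solution with
$$\zeta^*(0^-)=\zeta^*(0^+)\circ S.$$
In the units of $B$, and after centring, this datum is $\bar\xi_B(z+s(\rho),\rho)$. By (8), $|s|\le CaW^{-2}$ on the disc of $B$. Since $\int\bar\xi_B\,\partial_z\bar\Psi_B\,dz=0$, its functional $I$ is $O(a^2W^{-4})$.

In these units the interval $-W\le\tau\le0$ has length $W/a$. Thus $\int\ell=O(W^{-1})$, and Lemma 6 applies when $W$ is large, uniformly for small $a$. On this interval, $\zeta^*(\tau)$ is therefore a confined ring with centre $y+\tau+O(a)$. Its impulse $\int\rho\,\zeta^*=m$ is conserved.

*Step 3: realization.* We claim that for fixed large $W$ and small $a$, the following path is realizable on $K$:

> the flow of $\zeta^*$ for $-W\le\tau\le0$, then the passage of $A$, then the flow of $\zeta^*$ for $\tau\ge0$.

Apply Proposition 11 to $A$ with offset $0$ and to $\xi_a$ with offset $y+d(0)$. Consider the solution $\xi_\epsilon+\epsilon\zeta_\epsilon$ on $t\ge-W/\epsilon$. By Proposition 10, its time translate is again the solution of a list.

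We show by backward continuity that, for small $\epsilon$,
$$\operatorname{supp}\zeta_\epsilon(t)\subset\{a^3\le\rho\le\rho_A/2,\ |z-y-\epsilon t|\le1\}.\tag{9}$$
By Steps 1 and 2, the claimed limiting flow keeps the material disc $D_1$ of the small ring strictly inside this region. So statements 3 and 4 of Proposition 11 give (9) for $t\ge0$. That proposition also gives $Z(t)=Wt+o(1)$ for the centre of $A$ when $t\ge0$.

Suppose that (9) holds down to a time $t_1\in[-W/\epsilon,0]$, and that $A$ is confined with $|V-W|\le1$ on $[t_1,0]$. The external field on $A$ then satisfies
$$\|g(t)\|_{C^1}\le C_A\,a\,\epsilon\,(1+|t|)^{-3}\qquad(t\ge t_1),$$
with $C_A$ independent of $a$ and $\epsilon$. Apply Lemma 6 with $t_0=\infty$. We have $\ell\le C_A'a\epsilon$ and $\int_{t_1}^\infty\ell\le C_A'a$. So for small $a$, the ring $A$ stays strictly confined and $V-W=O(\epsilon)$.

It follows that $G\xi_\epsilon=O((1+|t|)^{-3})$ on compact sets. By statement 1 of Proposition 11 and dominated convergence,
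$$\int_{t_1}^\infty\|G\xi_\epsilon-\psi_A(\cdot-Wte)\|_{C^j}\,dt\to0$$
on compact sets, for every $j$.

Now apply (F2) to $\zeta_\epsilon$. It is bounded in every $C^j$, and $\zeta_\epsilon(\epsilon^{-1/2})\to\zeta^*(0^+)$. On $|t|\le\epsilon^{-1/2}$ the slow field has time integral $O(\epsilon^{1/2})$, so the flow converges to the passage of $A$. If $t_1\le-\epsilon^{-1/2}$, this gives $\zeta_\epsilon(-\epsilon^{-1/2})\to\zeta^*(0^-)$. At earlier times the fast field has time integral tending to zero, so (F2) gives $\zeta_\epsilon(t)-\zeta^*(\epsilon t)\to0$.

Thus the flow converges to the claimed one down to time $t_1$. This improves (9) and lets us take $t_1=-W/\epsilon$, which proves the claim.

*Step 4: the net effect.* Append the passage of the reflected ring. The resulting realizable path stays within $O(W^{-1})+O(m)$ of the identity in $C^k(K)$.

By (1), near $K$ the stream function of the small ring with centre $s$ is $m\big(H_s+O(a(1+|s|)^{-3})\big)$. Put
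$$H^-=\int_{y-W}^yH_s\,ds,\qquad H^+=\int_{y+d(0)}^\infty H_s\,ds.$$
As $a\to0$ with $W$ fixed, the endpoint of the path is
$$S^{-1}\circ(\mathrm{id}+m\nabla^\perp H^+)\circ S\circ(\mathrm{id}+m\nabla^\perp H^-)+o(m)=\mathrm{id}+m\nabla^\perp(H^-+H^+\circ S)+o(m).$$
Since $H_s\circ S=H_{s-d(\rho)}$ and $\int H_s\,ds=1$, formula (8) gives
$$H^-+H^+\circ S=1-\int_{-\infty}^{y-W}H_s\,ds-\int_y^{y+d(0)-d(\rho)}H_s\,ds=1-\frac\Gamma WH_y+O(W^{-2})$$
in $C^{k+1}(K)$.

Choose first $W$ large and then $a$ small. This proves (7) for $h=-H_y$, with $\nu=m\Gamma/W$. Exchanging $A$ with its reflection changes the sign of $d$ and proves (7) for $+H_y$. ∎

**Proposition 13.** *We have $\mathfrak g=C^\infty(\mathbb H)$. Every motion, restricted to a finite time interval, is realizable on every disc.*

*Proof.* Direct integration gives, in $C^\infty(\mathbb H)$ as $R\to\infty$,
$$\int_{-R}^RyH_y\,dy\to z,\qquad\int_{-R}^Ry^2H_y\,dy=z^2-\rho\log\rho+(\log(2R^2)-2)\rho+o(1).$$
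So $z\in\mathfrak g$. Dividing the second identity by $\log R$ shows that $\rho\in\mathfrak g$. The same identity then shows that $z^2-\rho\log\rho\in\mathfrak g$.

Since $\{h,z\}=\partial_\rho h$, the algebra contains $\rho^{-n}$ for all $n\ge1$. By polynomial approximation it contains all smooth functions of $\rho$, and hence also $z^2$. Since $\{h,z^2\}=2z\,\partial_\rho h$, it contains every function $z^n\beta(\rho)$. These span a dense subspace.

For the last assertion, approximate the Hamiltonian by one that is piecewise constant in time, and concatenate. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** We may assume that $\eta$ is nonincreasing.

We first note that small errors can be corrected. Let $E$ be an area-preserving embedding of $K$ close to the identity, and take the origin at the centre of $K$. The maps
$$E_\lambda(x)=\lambda E(0)+\lambda^{-1}\big(E(\lambda x)-E(0)\big)$$
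join $E$ to $DE(0)$, which can be joined to the identity in $SL_2(\mathbb R)$. This path consists of area-preserving embeddings and stays close to the identity. Since $K$ is simply connected, the path is generated by a Hamiltonian, which we extend with compact support.

We can therefore choose $\delta_n<\eta(n+1)/4$ with the following property. Every area-preserving embedding within $\delta_n$ of $\varphi_n|_K$ has image in a fixed compact subset of $\mathbb H$, and some motion carries it to $\varphi_n|_K$ while staying within $\eta(n+1)/4$ of $\varphi_n$.

We construct lists $\mathcal L_n$, with velocities $u^n$ and flows $X^n$, times $t_n\ge n$, and successive extensions of a homeomorphism $t:[0,n]\to[0,t_n]$, such that:

- (i) $\operatorname{dist}(X^n_{t(s)},\varphi_s)<\eta(s)$ for $0\le s\le n$;
- (ii) $\sup_{t\ge t_n}\operatorname{dist}(X^n_t,\varphi_n)<\delta_n$;
- (iii) $\|u^{n+1}(t)-u^n(t)\|_{H^n}\le2^{-n}$ for $0\le t\le t_n$.

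Start with the empty list and $t_0=0$. Given stage $n$, consider the path with three parts:

1. the tail $X^n_t$ for $t_n\le t\le\infty$;
2. the correction from $X_\infty^n$ to $\varphi_n$;
3. the prescribed maps $\varphi_s$ for $n\le s\le n+1$.

Parametrize this path by $s\in[n,n+1]$, running through the first two parts in a very short interval. It then stays within $\eta(n+1)/2$ of $\varphi_s$.

By Proposition 13, some list $\mathcal L'$ realizes the motions in the last two parts as accurately as we wish, on a disc containing a neighbourhood of $X^n_\infty(K)$. Put $\mathcal L_{n+1}=\mathcal L_n\cup\epsilon\mathcal L'$.

For small $\epsilon$, Proposition 11 gives (iii) and preserves the strict inequalities (i) on $[0,n]$. It also shows that $X^{n+1}_t$, for $t\ge t_n$, follows the three-part path as closely as we wish, up to reparametrization. Choose $t_{n+1}$ large and adjust the parametrization slightly so that it ends at $t_{n+1}$. This gives (i) and (ii) at stage $n+1$.

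By (iii), $u^n$ converges in every $H^k$, locally uniformly in time. The limit $u$ solves the Euler equations, and the flows converge smoothly on $K$ over bounded times. Passing to the limit in (i) proves the theorem. ∎

**Proof of Corollary 2.** We use Moore's construction [Mo] in its area-preserving form (compare [CMPP, O]).

Number the states $q=1,2,\dots$, let the alphabet be $\{0,\dots,m-1\}$, and put $B=2m+1$. For a tape $(a_i)$ with the head at position $0$, set
$$x(q,(a_i))=\Big(2q+\sum_{i\ge1}\frac{2a_{-i}+1}{B^i},\ \ \rho_0+\sum_{i\ge0}\frac{2a_i+1}{B^{i+1}}\Big),$$
where $\rho_0$ is a large integer.

Each triple $(q,a_{-1},a_0)$ determines a closed rectangle, and the gaps between the digits make these rectangles pairwise disjoint. On each non-halting rectangle, $\Delta$ is given by an affine map with linear part $\operatorname{diag}(B^j,B^{-j})$, where $|j|\le1$. Since $\Delta$ is injective, the image cylinders are disjoint, and so are their rectangles.

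Move the rectangles as follows during one unit of time.

1. Spread their centres far apart, and arrange the rectangles with disjoint $\rho$-ranges.
2. Slide the halting rectangles into $\{z>z_0+1\}$ and back. They are not tracked afterwards.
3. Deform the other rectangles by their linear parts and bring them to their targets, by reversing the first operation for the target family.

Choose $z_0$ so that the non-halting rectangles stay in $\{z<z_0-1\}$. Choose $\rho_0$ so that everything takes place in $\mathbb H$.

The tracked rectangles stay disjoint, and each one moves under a Hamiltonian of degree at most two. Cutting these off gives a smooth, compactly supported, $1$-periodic Hamiltonian that depends only on the transition table.

Its flow satisfies $\varphi_n(x(c))=x(\Delta^nc)$ whenever the right side is defined. The orbit of $x(c)$ reaches $\{z>z_0+1\}$ if $M$ halts on $c$, and stays in $\{z<z_0-1\}$ otherwise. Apply Theorem 1 with a disc $K$ containing all the rectangles and with $\eta(n)\le\eta_n$, and put $t_n=t(n)$. ∎

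**Proof of Corollary 3.** The space of embeddings is separable. It is path connected by the deformation $E_\lambda$ above, combined with a translation in $\rho$ to stay in $\mathbb H$. These paths are generated by compactly supported Hamiltonians. So some motion visits each member of a countable dense set infinitely often, at times tending to infinity. Apply Theorem 1 with $\eta(s)\to0$. ∎
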